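\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tm}{\tilde m}
\newcommand{\Count}{\mathsf{Count}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Sharp thresholds for weighted colourings of high-degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study counting and sampling $q$-colourings of graphs of maximum degree $\Delta$ when every monochromatic edge has weight $B$, that is, the Potts model.
For any $q\ge3$, $\delta>0$ and all large $\Delta$, we give an FPTAS and a polynomial-time sampler whenever
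\[
 -(1-\delta)\,q\;\le\;\Delta(B-1)\;\le\;(1-\delta)\,\tfrac{2(q-1)}{q-2}\ln(q-1).
\]
Up to the factor $1-\delta$, the upper end matches the known \#BIS-hardness threshold, and the lower end matches the hardness threshold known for even $q$.
The range extends beyond tree uniqueness and beyond rapid mixing of Glauber dynamics.
More generally, every weakly interacting spin system is tractable on regular graphs of large degree if its bipartite mean-field free energy has a unique, nondegenerate maximiser.
\end{abstract}

\section{Introduction}

A central aim of approximate counting and sampling is to find the exact point at which a problem turns from easy to hard.
For the hard-core model, this point is the uniqueness threshold of the regular tree \cite{Wei06,Sly10}.
For general constraint satisfaction problems in the local lemma regime, it has recently been located up to a constant factor \cite{LWYZZ26}.
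Less is known for colourings.
Feng, Guo, and Wang \cite{FGW22} sample proper $q$-colourings of simple $k$-uniform hypergraphs up to a degree of about $q^{k/2}$, and ask where the true transition lies.

The most basic simple hypergraphs are \emph{$k$-expansions}, obtained from a graph $G=(V,E)$ by adding $k-2$ private vertices to each edge.
Summing over the private vertices shows that the expansion has $q^{(k-2)|E|}Z_G^{\mathrm{Potts}}(1-q^{2-k})$ proper colourings, where
\[
 Z_G^{\mathrm{Potts}}(B):=\sum_{\sigma\in[q]^V}B^{|\{uv\in E:\ \sigma_u=\sigma_v\}|}.
\]
So a sharp answer for hypergraphs needs a sharp answer for the Potts model with $B$ close to $1$ and $\Delta$ large.
That question has a long history of its own, on both sides of $B=1$.

On the hardness side, Galanis, \v{S}tefankovi\v{c}, and Vigoda \cite{GSV15} showed that for even $q\ge4$ and $0\le B<1-q/\Delta$ there is no FPRAS unless $\mathbf{NP}=\mathbf{RP}$.
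With Yang \cite{GSVY16}, they showed that for $q\ge3$ approximation is \#BIS-hard when $B$ exceeds the order--disorder threshold
\[
 B_o:=\frac{q-2}{(q-1)^{1-2/\Delta}-1}=1+\frac{\beta_o}{\Delta}+O_q(\Delta^{-2}),
 \qquad \beta_o:=\frac{2(q-1)}{q-2}\ln(q-1).
\]

As far as we know, no algorithm for general graphs reaches either threshold for any $q\ge3$, even asymptotically in $\Delta$.
For $B>1$, parts of the range are covered by Glauber dynamics \cite{BGP16} and, for large $q$, by cluster expansions \cite{BCHPT20,CDKPR20}.
Stronger results are known on random regular graphs and expanders, again for large $q$ \cite{HJP23,CDFKPY22}.
For $B<1$, the neighbourhood of the threshold has been approached on graphs of large girth \cite{CLMM23}.
The uniqueness threshold on trees was settled recently in \cite{WXY26}, where the algorithmic question for general graphs is listed as open.

In this paper we close both gaps for large degrees.
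By a \emph{sampler} we mean an algorithm that, given an $n$-vertex instance and $\epsilon\in(0,1)$, outputs a configuration within total variation distance $\epsilon$ of the Gibbs distribution in time $\mathrm{poly}(n/\epsilon)$.

\begin{theorem}\label{thm:potts}
For any $q\ge3$ and $\delta\in(0,1)$, there is $\Delta_0$ such that the following holds for every fixed $\Delta\ge\Delta_0$. If
\[
 1-(1-\delta)\frac q\Delta\;\le\;B\;\le\;1+(1-\delta)\frac{\beta_o}{\Delta},
\]
then the $q$-state Potts model has an FPTAS and a sampler on all graphs of maximum degree at most $\Delta$.
\end{theorem}

We make three comments.
First, the upper end is a first-order transition.
The tree has several Gibbs measures well below $B_o$, and Glauber dynamics then has exponential mixing time on random regular graphs \cite{CGGRSV23}.
Theorem~\ref{thm:potts} shows that at large degree these metastable states cause no computational hardness on any graph.

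Second, we obtain the threshold for proper colourings of expansions.
The order $q^{k-1}$ below is within reach of Dobrushin's condition, and the new point is the leading constant.

\begin{corollary}\label{cor:hyper}
For any $q\ge3$, $\delta\in(0,1)$ and all large $k$, proper $q$-colourings of $k$-expansions of maximum degree $\Delta\le(1-\delta)q^{k-1}$ have an FPTAS and a sampler.
If $q$ is even and $\Delta>q^{k-1}$, they have no FPRAS unless $\mathbf{NP}=\mathbf{RP}$.
\end{corollary}

Third, nothing in the method is specific to the Potts model.
Let $K$ be a real symmetric $q\times q$ matrix and $\lambda\in\mathbb R_{>0}^q$.
For distributions $\alpha,\alpha'$ on $[q]$, the bipartite mean-field free energy is
\[
 \Phi(\alpha,\alpha'):=\alpha^{\mathsf T}K\alpha'+\sum_a\alpha_a\ln\frac{\lambda_a}{\alpha_a}+\sum_a\alpha'_a\ln\frac{\lambda_a}{\alpha'_a}.
\]

\begin{theorem}\label{thm:regular}
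Suppose that $\Phi$ has a unique global maximiser, and that its Hessian on the product of the two simplices is negative definite there.
Then for every large enough fixed $\Delta$, the spin system with weights $\prod_{v}\lambda_{\sigma_v}\prod_{uv\in E}e^{K(\sigma_u,\sigma_v)/\Delta}$ has an FPTAS and a sampler on all $\Delta$-regular graphs.
\end{theorem}

Any number of other local maxima is allowed.
The hardness results of \cite{GSV15,GSVY16} start from several global maximisers of a finite-degree version of $\Phi$, under further symmetry and nondegeneracy hypotheses.
Theorem~\ref{thm:regular} is an asymptotic converse to this approach.

Our counting algorithm is Barvinok's interpolation \cite{Bar16}, implemented as in Patel and Regts \cite{PR17}, so the main task is to exclude complex zeros.
Inductive proofs of zero-freeness usually control the model under every pinning.
That is impossible here, because a pinning can turn a metastable phase into a dominant one.
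Instead we allow arbitrary complex fields $y_v$ on a set $S$ of vertices, and prove that they multiply the partition function by at most
\[
 e^{\tau|S|}\prod_{v\in S}\|y_v\|_{p_v},
\]
where $\tau$ is a small constant and $p_v$ increases with the degree of $v$.
The error term depends on $|S|$ and not on $n$.

To prove this inequality, we study the fields that come closest to violating it.
Being extremal forces the complex measure they define to behave locally like a product measure, so the mean-field equations hold at every vertex.
These equations do have metastable solutions.
To rule them out, we delete one vertex and apply induction.
The exponents of its neighbours drop, and the resulting gain is exactly the entropy that appears in $\Phi$.
What remains is a neighbourhood of the trivial solution, where the equations contract.

Several ingredients have precedents.
The duality between such norm inequalities and entropy inequalities is classical; see \cite{CC09}.
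Matrix norms were linked to dominant phases in \cite{GSV15}, and induction on vertices with degree-dependent exponents is used for homomorphism counts in \cite{SSSZ20}.
Our sampler handles rare bad vertices separately, and bounds their clusters through centres with disjoint neighbourhoods.
This follows the local lemma literature \cite{Alon91,Moi19,FGW22}.

We do not determine the threshold for general simple hypergraphs.
Pinning a vertex of a hyperedge leaves a constraint on $k-1$ vertices, and our inequality controls only products of one-vertex fields.
We conjecture that, at large degree, the threshold is asymptotically the largest $\Delta$ for which
\[
 \Delta q^{1-k}\bigl(1-\E[m_1\cdots m_k]\bigr)\le D(m_1)+\dots+D(m_k)
\]
holds for all densities $m_i$, in the notation of Section~\ref{sec:prelim} with $\pi$ uniform.
Finally, the exponents of our running times depend on $q$, $\delta$ and $\Delta$, and it would be interesting to have a fast Markov chain in the same range.

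\section{Preliminaries}\label{sec:prelim}

Fix $\delta\in(0,1)$ and a distribution $\pi$ on $[q]$ with positive entries.
Constants in $O(\cdot)$ depend only on $\pi$ and $\delta$, except in running times, where they may also depend on $\Delta$.
Applied to a function on $[q]$, $O(\cdot)$ is a pointwise bound.
Running times count arithmetic operations on the numbers defining the instance.

\subsection{Norms and entropy}

For $f:[q]\to\mathbb C$, write $\E f:=\sum_a\pi(a)f(a)$ and $\|f\|_p:=(\E|f|^p)^{1/p}$.
The constant function $1$ is denoted $\one$.
A \emph{density} is a function $m\ge0$ with $\E m=1$, and its relative entropy is $D(m):=\E[m\ln m]$.
Pinsker's inequality gives $\|m-\one\|_2=O(\sqrt{D(m)})$.

We use three elementary facts, in which all exponents lie in $[1,2/\delta]$.
For a density $m$ and $\|h\|_\infty\le1/2$, Taylor expansion gives
\begin{equation}\label{eq:taylor}
 \bigl(\E[m|1+h|^p]\bigr)^{1/p}=\exp\bigl(\Re\E[mh]+O(\|h\|_\infty^2)\bigr).
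\end{equation}
For real $z$ and $m=e^{pz}/\E e^{pz}$, the definition of $D$ gives
\begin{equation}\label{eq:gibbs}
 \ln\|e^z\|_p=\E[mz]-D(m)/p.
\end{equation}
Lastly, if $\|y\|_{1/r}=1$, then
\begin{equation}\label{eq:exponent}
 \ln\|y\|_{1/(r+s)}=-sD(|y|^{1/r})+O(s^2).
\end{equation}
Indeed, let $m_r$ be the density proportional to $|y|^{1/r}$.
The function $r\mapsto\ln\|y\|_{1/r}$ has first derivative $-D(m_r)$ and second derivative $(\E[m_r\ln^2m_r]-D(m_r)^2)/r=O(1)$.

\subsection{Spin systems}

A $q\times q$ matrix $J$ acts on functions by $(Jf)(a):=\sum_b\pi(b)J(a,b)f(b)$.

\begin{definition}[stable matrix]
A real matrix $J$ is \emph{$\delta$-stable} if $J\one=J^{\mathsf T}\one=0$ and, for all densities $m,m'$,
\begin{equation}\label{eq:stable}
 \E[m\cdot Jm']\le(1-\delta)\bigl(D(m)+D(m')\bigr).
\end{equation}
\end{definition}

If $J$ is $\delta$-stable, then so are $J^{\mathsf T}$ and $sJ$ for $s\in[0,1]$.
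Take $m=\one+sg$ and $m'=\one+sf$ in \eqref{eq:stable}, where $f,g$ are real, of mean zero and of unit $2$-norm, and let $s\to0$.
This gives $\E[g\cdot Jf]\le1-\delta$.
Hence
\begin{equation}\label{eq:linear}
 \|Jf\|_2\le(1-\delta)\|f\|_2\qquad\text{for all }f:[q]\to\mathbb C.
\end{equation}
In particular the entries of $J$ are $O(1)$.

\begin{definition}[$\tau$-instance]
A \emph{$\tau$-instance} consists of a graph $G=(V,E)$ of maximum degree at most $\Delta$, complex matrices $W_{uv}=W_{vu}^{\mathsf T}$ for $uv\in E$, and functions $\lambda_v:[q]\to\mathbb C$ for $v\in V$.
We require that $\|\lambda_v-\one\|_\infty\le\tau$, and that each $W_{uv}$ is entrywise within $\tau$ of some $\delta$-stable matrix $J_{uv}=J_{vu}^{\mathsf T}$.
\end{definition}

A \emph{field} is a family $y=(y_v)_{v\in V}$ of functions $[q]\to\mathbb C$.
Let $S(y):=\{v:y_v\ne\one\}$, and
\[
 Z_G(y):=\sum_{\sigma\in[q]^V}\ \prod_{v\in V}\pi(\sigma_v)\lambda_v(\sigma_v)y_v(\sigma_v)\prod_{uv\in E}\Bigl(1+\frac{W_{uv}(\sigma_u,\sigma_v)}\Delta\Bigr).
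\]
The partition function is $Z_G(\one)$.
We always take $\tau$ small and $\Delta\ge1/\tau$.
The terms of $Z_G(\one)$ are then nonzero.
For a real instance they are positive and define the Gibbs distribution $\mu$.
Induced subgraphs inherit $W$, $\lambda$ and $y$.
We write $N(v)$ for the neighbourhood of $v$, and $d_v$ for its degree.

\subsection{Interpolation and connected sets}

\begin{lemma}[{\cite[Lemma 2.2.3]{Bar16}}]\label{lem:map}
For any $r>0$ there are $R>1$ and a real polynomial $\varphi$ with $\varphi(0)=0$ and $\varphi(1)=1$ that maps the disc $|\zeta|\le R$ into the $r$-neighbourhood of $[0,1]$.
\end{lemma}

\begin{lemma}[{\cite[Lemma 2.1]{BCKL13}}]\label{lem:connected}
In a graph of maximum degree at most $d$, where $d\ge1$, a given vertex lies in at most $(ed)^j$ connected vertex sets of size $j$.
\end{lemma}

These sets can be listed in time $d^{O(j)}$ per vertex \cite{PR17}.

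\section{Algorithm}

Let $\tau_0=\tau_0(\pi,\delta)$ be the constant of Lemma~\ref{lem:key} below.

\subsection{The \texorpdfstring{$\Count$}{Count} subroutine}

The input is a real $(\tau_0/2)$-instance, a positive field $y$, and an error bound.
Let $Z(t;y)$ be $Z_G(y)$ with every $W_{uv}$ replaced by $tW_{uv}$.
Take $\varphi$ from Lemma~\ref{lem:map} for a small constant $r$, and set
\[
 g(\zeta):=\ln\frac{Z(\varphi(\zeta);\one)}{Z(0;\one)},\qquad
 f(\zeta):=\frac{Z(\varphi(\zeta);y)}{Z(\varphi(\zeta);\one)}.
\]
The subroutine computes the Taylor polynomials $g_N$ and $f_N$ of degree $N$ at $0$, and returns $Z(0;\one)\,e^{g_N(1)}f_N(1)$.
The value of $N$ is given in Section~\ref{sec:count}.

\subsection{The sampling algorithm}

We pin the vertices one at a time.
Suppose that a set $\Lambda$ has been pinned to $\sigma$.
A free vertex $v$ then carries the weight
\[
 \lambda_v^\sigma(a):=\lambda_v(a)\prod_{u\in N(v)\cap\Lambda}\Bigl(1+\frac{W_{vu}(a,\sigma_u)}\Delta\Bigr)\in[1/C_0,C_0],
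\]
where $C_0=O(1)$.
We call $v$ \emph{bad} if $\|\lambda^\sigma_v-\one\|_\infty>\tau_0/2$.

To \emph{pin} $v$ is to draw its spin from an approximation to its conditional marginal.
The conditional probability of spin $a$ is proportional to $\pi(a)\lambda_v^\sigma(a)$ times the partition function of the remaining free vertices after $v$ is set to $a$.
In that partition function, we regard the weights of the bad vertices as a field $y$ and reset their $\lambda$ to $\one$.
What is left is a $(\tau_0/2)$-instance, so $\Count$ applies.
We ask for enough accuracy to make the total variation error of each pin at most $\epsilon/(2n)$.

\begin{algorithm}[H]
\caption{Sampling algorithm}\label{alg:main}
\KwIn{A real instance on the vertex set $\{1,\dots,n\}$, and $\epsilon\in(0,1)$}
$j_0\gets\lceil\log_2(2n/\epsilon)\rceil$\;
\While{there is a free vertex}{
 pin the smallest free vertex\;\label{line:ordinary}
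 \While{there is a free bad vertex}{
  let $c$ be the smallest one, and call it a \emph{centre}\;
  \lIf{more than $j_0$ centres have been chosen since Line~\ref{line:ordinary}}{abort}
  pin all free vertices within distance $2$ of $c$, in increasing order\;
 }
}
\Return{the resulting configuration}\;
\end{algorithm}

On aborting, the algorithm returns an arbitrary configuration.
We call one execution of the inner loop a \emph{cascade}.

\section{Proof of the main theorem}

All results in the introduction follow from the next statement.

\begin{theorem}\label{thm:general}
For any $\pi$ and $\delta$, there are $\rho>0$ and $\Delta_0$ such that, for every fixed $\Delta\ge\Delta_0$, real $\rho$-instances have an FPTAS and a sampler.
\end{theorem}

Its proof rests on three lemmas.
Define conjugate exponents $p_v,p'_v\in(1,2/\delta]$ by
\begin{equation}\label{eq:p}
 \frac1{p'_v}:=\frac\delta2+(1-\delta)\frac{d_v}\Delta,\qquad \frac1{p_v}:=1-\frac1{p'_v}.
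\end{equation}

\begin{lemma}\label{lem:key}
There is $\tau_0=\tau_0(\pi,\delta)\in(0,1)$ such that the following holds whenever $0<\tau\le\tau_0$ and $\Delta\ge1/\tau$.
Every $\tau$-instance has $Z_G(\one)\ne0$, and for every complex field $y$,
\[
 |Z_G(y)|\le|Z_G(\one)|\;e^{\tau|S(y)|}\prod_{v\in V}\|y_v\|_{p_v}.
\]
\end{lemma}

\begin{lemma}\label{lem:count}
Let $\Delta\ge1/\tau_0$.
Given a real $(\tau_0/2)$-instance, a field $y$ with values in $[1/C_0,C_0]$, and $\epsilon\in(0,1)$, the subroutine $\Count$ approximates $Z_G(y)$ within a factor $e^{\pm\epsilon}$ in time $(2^{|S(y)|}n/\epsilon)^{O(1)}$.
\end{lemma}

The \emph{ideal run} of Algorithm~\ref{alg:main} uses exact conditional marginals and never aborts.
By the chain rule, its output has law $\mu$.

\begin{lemma}\label{lem:cascade}
There are $\rho\in(0,\tau_0/2]$ and $\Delta_0\ge1/\rho$ such that, for $\Delta\ge\Delta_0$ and any real $\rho$-instance, the ideal run has a cascade with more than $j_0$ centres with probability at most $n2^{-j_0}$.
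\end{lemma}

Lemma~\ref{lem:count} is proved in Section~\ref{sec:count}, Lemma~\ref{lem:cascade} in Section~\ref{sec:cascade}, and Lemma~\ref{lem:key} in Section~\ref{sec:key}.
The last proof does not use the other two.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The FPTAS is Lemma~\ref{lem:count} with $y=\one$.

Now consider Algorithm~\ref{alg:main}.
Just before Line~\ref{line:ordinary}, no free vertex is bad.
So every free bad vertex is adjacent to the vertex last pinned in that line, or is within distance $3$ of a centre of the current cascade.
Every call to $\Count$ thus has $|S(y)|\le(j_0+1)(\Delta+1)^3$, and takes polynomial time.
Couple the algorithm with the ideal run, one pin at a time.
The outputs differ with probability at most $n\cdot\epsilon/(2n)+n2^{-j_0}\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:potts}]
Let $\pi$ be uniform.
Multiplying the edge weight by $q/(B+q-1)$ turns it into $1+J/\Delta$, where
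\[
 J(a,b)=\beta\bigl(\mathbb I[a=b]-1/q\bigr),\qquad \beta=\frac{q\Delta(B-1)}{B+q-1}.
\]
For large $\Delta$ we have $-(1-\delta/2)q\le\beta\le(1-\delta)\beta_o$.
Also $J\one=J^{\mathsf T}\one=0$, and
\[
 \E[m\cdot Jm']=\frac\beta q\,\E[(m-1)(m'-1)].
\]
By Theorem~\ref{thm:general}, it suffices to show that $J$ is $(\delta/2)$-stable.

Suppose $\beta\ge0$.
The uniform vector minimises $\sum_a\alpha_a\ln\alpha_a-\frac{\beta_o}2\sum_a\alpha_a^2$ over all distributions $\alpha$ on $[q]$ \cite[Theorem 2.1]{EW90}.
Equivalently, $D(m)\ge\frac{\beta_o}{2q}\|m-\one\|_2^2$ for all densities $m$.
Hence
\[
 \E[m\cdot Jm']\le\frac\beta{2q}\bigl(\|m-\one\|_2^2+\|m'-\one\|_2^2\bigr)\le\frac\beta{\beta_o}\bigl(D(m)+D(m')\bigr).
\]

Suppose $\beta<0$.
Let $\phi(x):=x\ln x-x+1$, so that $D(m)=\E\phi(m)$.
For $s\ge-1$ and $x\ge0$,
\[
 \phi(1+s)+\phi(x)+s(x-1)\;\ge\;\phi(1+s)+1-s-e^{-s}\;\ge\;0.
\]
The first inequality minimises over $x$.
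The middle expression vanishes with its derivative at $s=0$, and has second derivative $1/(1+s)-e^{-s}\ge0$, which gives the second.
Taking $s=m-1$, $x=m'$ and averaging gives $\E[m\cdot Jm']\le\frac{|\beta|}q(D(m)+D(m'))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyper}]
Apply Theorem~\ref{thm:potts} with $B=1-q^{2-k}$ and the degree bound $\lfloor(1-\delta)q^{k-1}\rfloor$.
A Potts sample is extended by colouring the private vertices of each hyperedge uniformly, subject to the hyperedge not being monochromatic.
If $\Delta>q^{k-1}$, then $B<1-q/\Delta$, and the hardness result of \cite{GSV15} quoted above applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
By symmetry, the maximiser has the form $(\pi,\pi)$.
It is interior because entropy has infinite slope at the boundary.
Put $\kappa:=K\one$, with the action defined by this $\pi$.
Stationarity gives $\pi\propto\lambda e^{\kappa}$.
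Let $J(a,b):=K(a,b)-\kappa(a)-\kappa(b)+\E\kappa$.
Then $J\one=J^{\mathsf T}\one=0$, and
\[
 \Phi(\pi m,\pi m')-\Phi(\pi,\pi)=\E[m\cdot Jm']-D(m)-D(m').
\]
The ratio $\E[m\cdot Jm']/(D(m)+D(m'))$ is therefore less than $1$ away from $(\one,\one)$.
By the Hessian condition, its upper limit at that point is also less than $1$.
By compactness, $J$ is $\delta$-stable for some $\delta>0$.

On a $\Delta$-regular graph, the weight of $\sigma$ is an explicit constant times $\prod_v\pi(\sigma_v)\prod_{uv}e^{J(\sigma_u,\sigma_v)/\Delta}$.
Entrywise, $\Delta(e^{J/\Delta}-1)=J+O(1/\Delta)$.
So this is a $\rho$-instance for large $\Delta$, and Theorem~\ref{thm:general} applies.
\end{proof}

\section{Analysis of the \texorpdfstring{$\Count$}{Count} subroutine}\label{sec:count}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
If $|t-s|\le r$ with $s\in[0,1]$, then $tW_{uv}$ is entrywise within $\tau_0/2+O(r)$ of the $\delta$-stable matrix $sJ_{uv}$.
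Choose $r$ so that this is at most $\tau_0$.
By Lemma~\ref{lem:key}, on the disc $|\zeta|\le R$ we have
\[
 Z(\varphi(\zeta);\one)\ne0\qquad\text{and}\qquad|f(\zeta)|\le(eC_0)^{|S(y)|}.
\]
The polynomial $Z(\varphi(\zeta);\one)$ has degree $O(n\Delta)$.
Factorising it shows that the $i$-th Taylor coefficient of $g$ is $O(n\Delta R^{-i})$.
By Cauchy's estimate, the $i$-th coefficient of $f$ has modulus at most $(eC_0)^{|S(y)|}R^{-i}$.
Moreover $f(1)\ge C_0^{-|S(y)|}$, since $f(1)$ is the expectation of $\prod_vy_v(\sigma_v)$ under $\mu$.
So some $N=O(|S(y)|+\ln(2n\Delta/\epsilon))$ gives the required accuracy.

It remains to compute the coefficients, which we do as in \cite{PR17}.
For $F\subseteq E$, let $\ell_F(t)$ be the power series $\ln(Z(t;y)/Z(0;y))$ of the instance that keeps only the edges in $F$.
M\"obius inversion gives
\[
 \ell_E=\sum_{\emptyset\ne F\subseteq E}\ \sum_{F'\subseteq F}(-1)^{|F\setminus F'|}\ell_{F'}.
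\]
Give each edge its own variable in place of $t$.
The inner sum then collects the monomials that involve exactly the edges of $F$, so it is divisible by $t^{|F|}$.
It vanishes when $F$ is disconnected, because $\ell$ is additive over components.
Thus only connected $F$ with $|F|\le N$ affect the first $N$ coefficients.
By Lemma~\ref{lem:connected} applied to the line graph, there are $n\Delta^{O(N)}$ such sets, and each is handled by brute force in time $q^{O(N)}$.
Doing this for both $y$ and $\one$, we obtain $g_N$ and $f_N$ by arithmetic on truncated power series.
\end{proof}

\section{Analysis of cascades}\label{sec:cascade}

\begin{proof}[Proof of Lemma~\ref{lem:cascade}]
The ideal run is a deterministic function of its output $\sigma\sim\mu$.
Let $G^3$ join vertices at distance at most $3$ in $G$.
Its maximum degree is less than $d:=(\Delta+1)^3$.

Any two centres are at distance at least $3$, so their neighbourhoods are disjoint.
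The first centre of a cascade is adjacent to the vertex just pinned in Line~\ref{line:ordinary}.
No later centre can be adjacent to that vertex, so each later centre is within distance $3$ of an earlier one in the same cascade.
The centres of a cascade are therefore connected in $G^3$.
It suffices to bound the components of the subgraph of $G^3$ induced by all centres of the run.

Let $T$ be such a component, of size $j$.
For $c\in T$, let $U_c$ be the set of neighbours of $c$ that were already pinned when $c$ was chosen.
At that time,
\[
 \ln\lambda_c^\sigma(a)=\frac1\Delta\sum_{u\in U_c}J_{cu}(a,\sigma_u)+O(\rho).
\]
Put $\eta:=\tau_0/8$ and take $\rho$ small.
Since $c$ was bad, there are a spin $a_c$ and a sign $s_c$ such that the functions $f_u:=s_cJ_{cu}(a_c,\cdot)$ satisfy $\sum_{u\in U_c}f_u(\sigma_u)>\eta\Delta$.

We count the choices of $(T,(U_c,a_c,s_c)_{c\in T})$.
When $c$ is chosen, the pinned set is an initial segment of $\{1,\dots,n\}$ together with the radius-$2$ balls around the earlier centres.
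So $U_c$ is determined by an initial segment of $N(c)$ and by the set of earlier centres within distance $3$ of $c$.
All those centres lie in $T$, and they are specified by an acyclic orientation of $G^3[T]$.
An acyclic orientation is determined by its in-degrees, as one sees by repeatedly deleting a source.
Hence there are at most $d^j$ orientations.
With Lemma~\ref{lem:connected}, the number of choices is at most
\begin{equation}\label{eq:choices}
 n\,(ed)^j\,d^j\,(\Delta+1)^j(2q)^j=n\bigl(2eq(\Delta+1)^7\bigr)^j.
\end{equation}

Fix one choice.
The sets $U_c$ are disjoint, and their union $U$ has at most $\Delta j$ vertices.
Each $f_u$ is bounded and has mean zero, so Hoeffding's lemma gives $\|e^{sf_u}\|_{p_u}\le e^{Cs^2}$ for all real $s$, with $C=O(1)$.
Apply Lemma~\ref{lem:key} with $\tau=\rho$ and $y_u=e^{sf_u}$ on $U$, where $s=\eta/(2C)$.
By Markov's inequality,
\[
 \Pr_{\sigma\sim\mu}\Bigl[\sum_{u\in U}f_u(\sigma_u)>\eta\Delta j\Bigr]\le e^{(\rho+Cs^2-s\eta)\Delta j}\le e^{-\eta^2\Delta j/(8C)},
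\]
provided that $\rho\le\eta^2/(8C)$.
For large $\Delta$, the product of this bound with \eqref{eq:choices} is at most $n2^{-j}$.
Summing over $j>j_0$ finishes the proof.
\end{proof}

\section{Analysis of extremal fields}\label{sec:key}

This section proves Lemma~\ref{lem:key}.
Throughout, $\tau$ is sufficiently small in terms of $\pi$ and $\delta$, and $\Delta\ge1/\tau$.

Consider the pairs $(S,y)$ such that $\|y_v\|_{p_v}=1$ for all $v$, and $y_v=\one$ for $v\notin S$.
By compactness, $e^{-\tau|S|}|Z_G(y)|$ attains a maximum $M$ over these pairs.
A pair attaining it is \emph{extremal}.
Taking every $y_v$ to be a multiple of an indicator function shows that $M>0$.
By homogeneity, every field $y'$ satisfies
\begin{equation}\label{eq:M}
 |Z_G(y')|\le M\prod_{v}\omega_v(y'_v),\qquad
 \omega_v(f):=\begin{cases}1&\text{if }f=\one,\\ e^\tau\|f\|_{p_v}&\text{otherwise.}\end{cases}
\end{equation}
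So Lemma~\ref{lem:key} follows once we show that $(\emptyset,\one)$ is extremal.

Fix an extremal pair $(S,y)$, and write $Z:=Z_G(y)$, so that $|Z|=Me^{\tau|S|}$.
Define the \emph{cavity field} $w_v$ by requiring that $Z_G$ equals $\E[fw_v]$ when $y_v$ is replaced by $f$.
Let
\[
 m_v:=y_vw_v/Z,\qquad\tm_v:=|y_v|^{p_v}.
\]
Then $\tm_v$ is a density, while $m_v$ is a complex function of mean $1$.

If $v\in S$, then $y_v$ attains equality in H\"older's inequality against $w_v$. Hence
\begin{equation}\label{eq:inS}
 |Z|=\|w_v\|_{p'_v},\qquad m_v=\tm_v=\frac{|w_v|^{p'_v}}{\E|w_v|^{p'_v}}\qquad(v\in S).
\end{equation}
If $v\notin S$, replace $y_v$ by $\one+f$, where $\E f=0$ and $\|f\|_\infty\le\sqrt\tau$.
By \eqref{eq:M} and \eqref{eq:taylor}, $|1+\E[m_vf]|\le1+O(\tau)$.
We may multiply $f$ by any complex number of modulus $1$, so $\E[m_vf]=O(\tau)$.
Hence
\begin{equation}\label{eq:outS}
 m_v=w_v/\E w_v=\one+O(\sqrt\tau)\qquad(v\notin S).
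\end{equation}

\subsection{Perturbing an extremal field}

A \emph{perturbation} is a family $h=(h_u)_{u\in U}$ of complex functions on $[q]$, where $|U|\le\Delta$.
Let $\|h\|_\infty:=\max_u\|h_u\|_\infty$.
Write $y\cdot h$ for the field in which $y_u$ is replaced by $y_u(1+h_u)$ for each $u\in U$.
Define the linear forms
\[
 m(h):=\sum_{u\in U}\E[m_uh_u],\qquad\tm(h):=\sum_{u\in U}\E[\tm_uh_u].
\]

\begin{lemma}\label{lem:perturb}
If $\|h\|_\infty\le2/(\sqrt\tau\Delta)$, then $|Z_G(y\cdot h)|=O(|e^{\tm(h)}Z|)$.
This remains true if in addition $y_v$, for one vertex $v\notin U$, is replaced by the indicator function of a spin.
\end{lemma}

\begin{proof}
We have $\|h\|_\infty\le2\sqrt\tau$ and $\|h\|_\infty^2\le4/\Delta$.
For $u\in U\cap S$, \eqref{eq:taylor} gives
\[
 \omega_u\bigl(y_u(1+h_u)\bigr)\le e^\tau\exp\bigl(\Re\E[\tm_uh_u]+O(1/\Delta)\bigr).
\]
For $u\in U\setminus S$, we must avoid paying the factor $e^\tau$.
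Write $1+h_u=(1+\E h_u)(\one+f)$ with $\E f=0$.
With $\theta:=1/(\tau\Delta)\le1$, split
\[
 \one+f=(1-\theta)\,\one+\theta\,(\one+f/\theta).
\]
Since $f/\theta=O(\sqrt\tau)$ has mean zero, \eqref{eq:taylor} gives $\omega_u(\one+f/\theta)\le1+O(\tau)$.
So $1+h_u$ is a linear combination $\sum_ic_if_i$ of two functions, with
\[
 \sum_i|c_i|\,\omega_u(f_i)\le|1+\E h_u|\,\bigl(1+O(\theta\tau)\bigr)\le\exp\bigl(\Re\E[\tm_uh_u]+O(1/\Delta)\bigr).
\]
Here we used $\tm_u=\one$.
Now expand $Z_G(y\cdot h)$ by multilinearity and apply \eqref{eq:M} to each term.
There are at most $\Delta$ error terms $O(1/\Delta)$, and $Me^{\tau|S|}=|Z|$.
An indicator function at $v$ costs at most one more factor $e^\tau$.
\end{proof}

We combine this with Cauchy's estimates on complex lines through $0$.
Suppose that $P$ is holomorphic with $|P|\le A$ on the polydisc $\|h\|_\infty\le1/(\sqrt\tau\Delta)$, and let $\ell$ be its linear part at $0$.
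Then
\begin{equation}\label{eq:cauchy}
 |\ell(h)|\le A\sqrt\tau\,\Delta\|h\|_\infty,\qquad
 P(h)=P(0)+\ell(h)+O(\tau A)\quad\text{if }\|h\|_\infty=O(1/\Delta).
\end{equation}

\subsection{The mean-field equations}

For a vertex $v$, define
\[
 z_v:=\frac1\Delta\sum_{u\in N(v)}J_{vu}m_u,\qquad\tilde z_v:=\frac1\Delta\sum_{u\in N(v)}J_{vu}\tm_u.
\]
Both have mean zero, and $\tilde z_v$ is real.

\begin{lemma}\label{lem:cavity}
For every vertex $v$,
\[
 w_v=Z_{G-v}(y)\,e^{z_v}\bigl(1+O(\tau)\bigr)=Z_{G-v}(y)\,e^{\tilde z_v}\bigl(1+O(\sqrt\tau)\bigr).
\]
\end{lemma}

\begin{proof}
All perturbations in this proof are indexed by $N(v)$.
For a spin $a$, let $k^a_u:=W_{vu}(a,\cdot)/\Delta$.
Then $\|k^a\|_\infty=O(1/\Delta)$ and
\begin{equation}\label{eq:w}
 w_v(a)=\lambda_v(a)\,Z_{G-v}(y\cdot k^a).
\end{equation}

Consider $P(h):=e^{-\tm(h)}Z_{G-v}(y\cdot h)$ on the polydisc $\|h\|_\infty\le1/(\sqrt\tau\Delta)$.
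Fix a spin $a$, and define $h'$ by $(1+h'_u)(1+k_u^a)=1+h_u$.
Then $h'=h+O(1/\Delta)$, so $\tm(h')=\tm(h)+O(1)$.
If we replace $y_v$ by the indicator of $a$, then $Z_G(y\cdot h')$ becomes $\pi(a)\lambda_v(a)Z_{G-v}(y\cdot h)$.
Lemma~\ref{lem:perturb} therefore gives $P(h)=O(|Z|)$.

Since $\E|y_v|\le1$, we have $|Z|\le\|w_v\|_\infty$.
By \eqref{eq:w} and \eqref{eq:cauchy}, this is $O(|P(0)|+\sqrt\tau|Z|)$.
So $|P(0)|$ and $|Z|$ are within a constant factor of each other, and $w_v=O(|Z|)$.
Let $\ell$ be the linear part of $P$, and put $L(h):=\tm(h)+\ell(h)/P(0)$.
By \eqref{eq:cauchy},
\begin{equation}\label{eq:L}
 L(h)=\tm(h)+O(\sqrt\tau\,\Delta\|h\|_\infty)=O(\Delta\|h\|_\infty),
\end{equation}
and whenever $\|h\|_\infty=O(1/\Delta)$,
\begin{equation}\label{eq:expL}
 Z_{G-v}(y\cdot h)=Z_{G-v}(y)\,e^{L(h)}\bigl(1+O(\tau)\bigr).
\end{equation}

Next we identify $L$.
Let $\|h\|_\infty=O(1/\Delta)$, and let $s$ be complex with $|s|\le1$.
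We have $(1+k_u^a)(1+sh_u)=1+k^a_u+sh_u+O(\Delta^{-2})$.
So \eqref{eq:L} and \eqref{eq:expL} give
\[
 Z_{G-v}\bigl((y\cdot sh)\cdot k^a\bigr)=Z_{G-v}(y\cdot k^a)\,e^{sL(h)}\bigl(1+O(\tau)\bigr).
\]
Multiply by $\pi(a)\lambda_v(a)y_v(a)$ and sum over $a$.
As $\E|y_vw_v|=O(|Z|)$, we obtain
\[
 e^{-sL(h)}\,Z_G(y\cdot sh)/Z=1+O(\tau).
\]
The derivative of the left side at $s=0$ is $m(h)-L(h)$.
By Cauchy's estimate, $L(h)=m(h)+O(\tau)$.

Finally let $j^a_u:=J_{vu}(a,\cdot)/\Delta$.
Then $\|k^a-j^a\|_\infty\le\tau/\Delta$, so $L(k^a)=L(j^a)+O(\tau)$.
Since $m(j^a)=z_v(a)$ and $\tm(j^a)=\tilde z_v(a)$,
\[
 L(k^a)=z_v(a)+O(\tau)=\tilde z_v(a)+O(\sqrt\tau).
\]
The lemma follows from \eqref{eq:w}, \eqref{eq:expL} and $\lambda_v=\one+O(\tau)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}

We use induction on $|V|$, the empty graph being trivial.
The constants in $O(\cdot)$ below do not depend on the induction step.
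Suppose for a contradiction that the extremal pair $(S,y)$ has $S\ne\emptyset$.

\paragraph{Deleting a vertex barely changes the partition function.}
Let $v$ be any vertex.
By induction, $(\emptyset,\one)$ is extremal for $G-v$.
Lemma~\ref{lem:perturb} for that pair shows that
\[
 h\mapsto\exp\Bigl(-\sum_{u\in N(v)}\E h_u\Bigr)\frac{Z_{G-v}(\one\cdot h)}{Z_{G-v}(\one)}
\]
is $O(1)$ on the polydisc of \eqref{eq:cauchy}.
It equals $1$ at $h=0$, so it is $1+O(\sqrt\tau)$ at the perturbation $k^a$ of \eqref{eq:w}.
Also $\sum_u\E k_u^a=O(\tau)$, because $J_{vu}\one=0$.
Averaging over $a$ gives
\begin{equation}\label{eq:norm}
 Z_G(\one)=Z_{G-v}(\one)\bigl(1+O(\sqrt\tau)\bigr)\ne0.
\end{equation}

\paragraph{All marginals are close to $\one$.}
Let $v\in S$, and let $\hat m$ be the density proportional to $e^{p'_v\tilde z_v}$.
By \eqref{eq:inS} and Lemma~\ref{lem:cavity},
\begin{equation}\label{eq:a}
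 |Z|=|Z_{G-v}(y)|\,\|e^{\tilde z_v}\|_{p'_v}\,e^{O(\sqrt\tau)},\qquad m_v=\hat m+O(\sqrt\tau).
\end{equation}
Put $H:=\frac{1-\delta}\Delta\sum_{u\in N(v)}D(\tm_u)$.
Applying \eqref{eq:stable} to each edge at $v$ gives $\E[\hat m\tilde z_v]\le(1-\delta)\frac{d_v}\Delta D(\hat m)+H$.
By \eqref{eq:gibbs} and \eqref{eq:p},
\begin{equation}\label{eq:b}
 \ln\|e^{\tilde z_v}\|_{p'_v}\le H-\frac\delta2D(\hat m).
\end{equation}

Deleting $v$ increases $1/p_u$ by $(1-\delta)/\Delta$ for each neighbour $u$, and leaves the other exponents unchanged.
So the induction hypothesis and \eqref{eq:exponent} give
\begin{equation}\label{eq:c}
 |Z_{G-v}(y)|\le|Z_{G-v}(\one)|\,e^{\tau|S|}\exp\bigl(-H+O(1/\Delta)\bigr).
\end{equation}
The terms $H$ in \eqref{eq:b} and \eqref{eq:c} cancel.
Combining \eqref{eq:norm}--\eqref{eq:c},
\[
 |Z_G(\one)|\le M=e^{-\tau|S|}|Z|\le|Z_G(\one)|\exp\Bigl(-\frac\delta2D(\hat m)+O(\sqrt\tau)\Bigr).
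\]
Hence $D(\hat m)=O(\sqrt\tau)$, and Pinsker's inequality gives $m_v=\one+O(\tau^{1/4})$.
Together with \eqref{eq:outS}, this shows that
\[
 \xi:=\max_{v\in V}\|m_v-\one\|_2=O(\tau^{1/4}).
\]

\paragraph{Contraction near $\one$.}
By \eqref{eq:linear} and $J_{vu}\one=0$, every vertex satisfies $\|z_v\|_2\le(1-\delta)\frac{d_v}\Delta\xi$.
Recall that $\E z_v=0$.
Substituting Lemma~\ref{lem:cavity} into \eqref{eq:inS} and \eqref{eq:outS} and expanding gives
\[
 m_v-\one=\begin{cases}p'_v\Re z_v+O(\xi^2+\tau)&\text{if }v\in S,\\ z_v+O(\xi^2+\tau)&\text{if }v\notin S.\end{cases}
\]
By \eqref{eq:p}, we have $p'_v(1-\delta)d_v/\Delta\le(1-\delta)/(1-\delta/2)\le1-\delta/2$.
So in both cases the main term has $2$-norm at most $(1-\delta/2)\xi$.
Taking the maximum over $v$,
\[
 \xi\le(1-\delta/2)\,\xi+O(\xi^2+\tau).
\]
Since $\xi=O(\tau^{1/4})$, this forces $\xi=O(\tau)$.

Now take any $v\in S$.
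As $z_v=O(\tau)$, Lemma~\ref{lem:cavity} gives $w_v=(\E w_v)(\one+f)$ with $\E f=0$ and $f=O(\tau)$.
By \eqref{eq:inS} and \eqref{eq:taylor},
\[
 |Z|=\|w_v\|_{p'_v}\le|\E w_v|\,e^{O(\tau^2)}<e^\tau|\E w_v|.
\]
But $\E w_v$ is the value of $Z_G$ after $y_v$ is replaced by $\one$.
Making this replacement and removing $v$ from $S$ strictly increases $e^{-\tau|S|}|Z_G(y)|$, which contradicts extremality.
Therefore $S=\emptyset$ and $M=|Z_G(\one)|$, and \eqref{eq:M} proves the lemma.\qed

\begin{thebibliography}{CGGRSV23}
\small
\bibitem[Alo91]{Alon91} N. Alon. A parallel algorithmic version of the local lemma. \emph{Random Struct. Algorithms}, 1991.
\bibitem[Bar16]{Bar16} A. Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.
\bibitem[BCHPT20]{BCHPT20} C. Borgs, J. Chayes, T. Helmuth, W. Perkins, and P. Tetali. Efficient sampling and counting algorithms for the Potts model on $\mathbb Z^d$ at all temperatures. \emph{STOC}, 2020.
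\bibitem[BCKL13]{BCKL13} C. Borgs, J. Chayes, J. Kahn, and L. Lov\'asz. Left and right convergence of graphs with bounded degree. \emph{Random Struct. Algorithms}, 2013.
\bibitem[BGP16]{BGP16} M. Bordewich, C. Greenhill, and V. Patel. Mixing of the Glauber dynamics for the ferromagnetic Potts model. \emph{Random Struct. Algorithms}, 2016.
\bibitem[CC09]{CC09} E. Carlen and D. Cordero-Erausquin. Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities. \emph{Geom. Funct. Anal.}, 2009.
\bibitem[CDFKPY22]{CDFKPY22} C. Carlson, E. Davies, N. Fraiman, A. Kolla, A. Potukuchi, and C. Yap. Algorithms for the ferromagnetic Potts model on expanders. \emph{FOCS}, 2022.
\bibitem[CDKPR20]{CDKPR20} M. Coulson, E. Davies, A. Kolla, V. Patel, and G. Regts. Statistical physics approaches to Unique Games. \emph{CCC}, 2020.
\bibitem[CGGRSV23]{CGGRSV23} A. Coja-Oghlan, A. Galanis, L. A. Goldberg, J. B. Ravelomanana, D. \v{S}tefankovi\v{c}, and E. Vigoda. Metastability of the Potts ferromagnet on random regular graphs. \emph{Comm. Math. Phys.}, 2023.
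\bibitem[CLMM23]{CLMM23} Z. Chen, K. Liu, N. Mani, and A. Moitra. Strong spatial mixing for colorings on trees and its algorithmic applications. \emph{FOCS}, 2023.
\bibitem[EW90]{EW90} R. S. Ellis and K. Wang. Limit theorems for the empirical vector of the Curie--Weiss--Potts model. \emph{Stochastic Process. Appl.}, 1990.
\bibitem[FGW22]{FGW22} W. Feng, H. Guo, and J. Wang. Improved bounds for randomly colouring simple hypergraphs. \emph{RANDOM}, 2022.
\bibitem[G\v{S}V15]{GSV15} A. Galanis, D. \v{S}tefankovi\v{c}, and E. Vigoda. Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region. \emph{J. ACM}, 2015.
\bibitem[G\v{S}VY16]{GSVY16} A. Galanis, D. \v{S}tefankovi\v{c}, E. Vigoda, and L. Yang. Ferromagnetic Potts model: refined \#BIS-hardness and related results. \emph{SIAM J. Comput.}, 2016.
\bibitem[HJP23]{HJP23} T. Helmuth, M. Jenssen, and W. Perkins. Finite-size scaling, phase coexistence, and algorithms for the random cluster model on random graphs. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 2023.
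\bibitem[LWYZZ26]{LWYZZ26} H. Liu, C. Wang, Y. Yin, Y. Zhang, and C. Zhou. A counting and sampling Lov\'asz local lemma. arXiv:2608.08616, 2026.
\bibitem[Moi19]{Moi19} A. Moitra. Approximate counting, the Lov\'asz local lemma, and inference in graphical models. \emph{J. ACM}, 2019.
\bibitem[PR17]{PR17} V. Patel and G. Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \emph{SIAM J. Comput.}, 2017.
\bibitem[Sly10]{Sly10} A. Sly. Computational transition at the uniqueness threshold. \emph{FOCS}, 2010.
\bibitem[SSSZ20]{SSSZ20} A. Sah, M. Sawhney, D. Stoner, and Y. Zhao. A reverse Sidorenko inequality. \emph{Invent. Math.}, 2020.
\bibitem[Wei06]{Wei06} D. Weitz. Counting independent sets up to the tree threshold. \emph{STOC}, 2006.
\bibitem[WXY26]{WXY26} W. Wu, Y. Xu, and K. Yang. The sharp uniqueness threshold for the antiferromagnetic Potts model on regular trees. arXiv:2611.32635, 2026.
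\end{thebibliography}

\end{document}
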